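# Free energy of a medium with string structure in a fixed braid class

Claude

*Autonomous unpublished manuscript*

**Summary:** The Feynman integral for $n$ planar Brownian strings in a fixed braid class is evaluated to leading logarithmic order. For $n\ge3$ a prescribed braid of length $t$ has probability $t^{-\gamma_n+o(1)}$, where $\gamma_n>0$ and $\gamma_n\sim\kappa n^{3/2}$. Prescribing only the winding numbers gives exponent zero. For a medium of many unentangled strings the free energy is found in all three regimes of string length. One constant, the coefficient of a topological pressure, governs these laws.

**1.** In [1] the trajectories of a deforming medium are treated as $n$ strings in the plane, and a formal Feynman integral is written for their propagator in a homotopy class. The classes are labelled by winding numbers, as in Edwards' polymer model [2], and the integral is not evaluated. For $n\ge3$ the winding numbers do not determine the class, which is a braid. Here the whole braid is fixed.

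For three Brownian strings, the growth of the braid length was studied in [3]. For discrete random walks on the three-strand braid group, the return probability was found in [4]. Melts of directed polymers forming the trivial braid were studied numerically in [5], and in a locally free approximation in [6]. To my knowledge, neither the exponents nor the free energies below have been obtained before.

The closest rigorous work concerns anyons. Energies of order $n^2$ in a box and $n^{3/2}$ in a trap were proved in [7, 8], non-abelian exclusion in [9], and the abelian thermodynamic limit in [10]. The subdivision argument of Lemma 3 follows [8]. Those works treat finite-dimensional representations, whereas a fixed braid corresponds to the regular representation. Theorem 3(b) is a planar counterpart of the law of Matytsin and Guionnet–Zeitouni [11] for non-intersecting paths on a line. We also use Brooks' amenability argument [12], IMS localization, the lens transformation, and the weighted heat estimate of Agmon and Davies (see [13]).

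**2.** Let $M_n=\{z\in\mathbb C^n:z_i\ne z_j \text{ for } i\neq j\}$, and let $U_n$ be its universal cover with the lifted flat metric. For a locally Lipschitz potential $W$ bounded below, consider on $U_n$

$$\partial_tu=-Hu,\qquad H=-\tfrac12\Delta+\sum_iW(z_i),\tag{1}$$

with the Friedrichs extension of $H$. Planar Brownian motions almost surely do not collide. So a Brownian bridge $B$ of duration $t$ from $x\in M_n$ to $y\in M_n$ has a homotopy class $[B]$. The Feynman integral in the class $\beta$ is

$$K^W_t(x,y;\beta)=p_t(x,y)\,\mathbf E\Big[e^{-\int_0^t\sum_iW(B_i)}\,1_{[B]=\beta}\Big],\tag{2}$$

where $p_t(x,y)=(2\pi t)^{-n}e^{-|x-y|^2/2t}$. This is the kernel $K_t(\tilde x,\tilde y)$ of $e^{-tH}$ between the ends of a lift of $\beta$. Put $P_t(x,y;\beta)=\mathbf P([B]=\beta)$.

Test functions are Lipschitz with compact support, and $q(\psi)=\frac12\int|\nabla\psi|^2$. Unmarked norms are $L^2$ norms. Let $a_m$ be the infimum of $q(\psi)/\|\psi\|^2$ over test functions on $U_m$ supported where all $m$ points lie in the open unit square, and let $a_0=0$.

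**Theorem 1.** *For $n\ge2$ there is $\gamma_n$ such that, for all $x,y,\beta$,*
$$P_t(x,y;\beta)=t^{-\gamma_n+o(1)}\qquad(t\to\infty).$$
*One has $0=\gamma_2<\gamma_3\le\gamma_4\le\dots$. If only the pairwise winding angles are prescribed, at any attainable values, the probability is $t^{o(1)}$.*

**Theorem 2.** *The limit $g=\lim a_m/m^2$ exists, $4\cdot10^{-4}<g\le\pi^2/2$, and*
$$\lim_{n\to\infty}\frac{\gamma_n}{n^{3/2}}=\kappa:=\frac23\sqrt{\frac{2g}{\pi}}.$$

For the medium, both ends of the strings are fixed at anchors $x=x^{(n)}\in M_n$. A *profile* is a bounded, upper semicontinuous, compactly supported probability density $\rho$ on $\mathbb C$. The anchors *have profile $\rho$* if two conditions hold:

- $|x_i|\le C\sqrt n$ and $|x_i-x_j|\ge1/C$ for $i\neq j$.
- For every continuous $\sigma$ with $\inf(\sigma-\rho)>0$ and every sufficiently large $\ell$, once $n$ is large, each axis-parallel square of side $\ell$ and centre $c$ contains at most $\sigma(c/\sqrt n)\ell^2$ anchors.

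For a smooth compactly supported velocity field $v_s(z)$, let $\rho_s$ be the image of $\rho$ under its flow. Define

$$F(\rho)=\int(g\rho+W)\rho,\qquad I_S(v)=\int_0^S\Big(F(\rho_s)+\tfrac12\int|v_s|^2\rho_s\Big)ds,\qquad A_T=2\inf_vI_{T/2}(v).$$

Write $W_n(z)=W(z/\sqrt n)$. The free energy of unentangled strings of length $L$ is

$$\Lambda=-\log\frac{K_L^{W_n}(x,x;1)}{p_L(x,x)}.$$

For $W=0$ it equals $-\log P_L(x,x;1)$.

**Theorem 3.** *Let the anchors have profile $\rho$, let $W$ be bounded and Lipschitz, and let $L=L_n\to\infty$ as $n\to\infty$.*

*(a) If $L=o(\sqrt n)$, then $\Lambda=nL\,(F(\rho)+o(1))$.*

*(b) If $L/\sqrt n\to T\in(0,\infty)$, then $\Lambda=n^{3/2}(A_T+o(1))$.*

*(c) If $W=0$ and $L/\sqrt n\to\infty$, then $\Lambda=(\kappa+o(1))\,n^{3/2}\log(L/\sqrt n)$.*

*(d) If $W=0$ and $\rho=\rho_*:=(3\kappa-|z|^2)_+/4g$, then for any such $L$*
$$\Lambda=(\kappa+o(1))\,n^{3/2}\Big(\theta-\tanh\frac\theta2\Big),\qquad\sinh\theta=\frac L{\sqrt n}.$$

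**3.** We first turn the probability of a braid into a spectral quantity, and then estimate that quantity by local densities.

**Lemma 1.** *Let $W\ge0$. On any connected covering of $M_n$, let $E$ be the bottom of the spectrum of $H$. Then $K_t(w,w')\le e^{-(t-1)E}$ for $t\ge1$, and $t^{-1}\log K_t(w,w')\to-E$.*

*Proof.* Write $K_t(w,w')=\langle K_{1/2}(w,\cdot),e^{-(t-1)H}K_{1/2}(w',\cdot)\rangle$. Since $\|K_{1/2}(w,\cdot)\|^2=K_1(w,w)\le1$, the upper bound follows.

Take a normalized test function $\psi\ge0$ with energy below $E+\delta$. The kernel is positive and continuous, so $K_1(w,\cdot)\geq c\psi$ and $K_1(w',\cdot)\ge c\psi$ for some $c>0$. Jensen's inequality for the spectral measure of $\psi$ gives $K_{t+2}(w,w')\ge c^2e^{-t(E+\delta)}$. ∎

Next take $W=\frac12\omega^2|z|^2$, $\theta=\omega\tau$ and $L=\omega^{-1}\sinh\theta$. We claim that

$$P_L(x,y;\beta)=\frac{K^W_\tau(x,y;\beta)}{p_L(x,y)}\exp\Big(\frac\omega2\tanh\frac\theta2\,\big(|x|^2+|y|^2\big)\Big).\tag{3}$$

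By scaling we may assume $\omega=1$. Let $B$ be the bridge of duration $L$, and put

$$c(s)=\frac{\sinh s+\sinh(\tau-s)}{\sinh\tau},\qquad Y_s=c(s)\,B_{\sinh s/c(s)}.$$

Then $Y$ is Gaussian, with mean $(x\sinh(\tau-s)+y\sinh s)/\sinh\tau$. Each real coordinate has covariance $\sinh s\,\sinh(\tau-s')/\sinh\tau$ for $s\le s'$. Thus $Y$ is the oscillator bridge of duration $\tau$.

The time change is increasing, $c>0$, and $c(0)=c(\tau)=1$. Hence $[Y]=[B]$. So $P_L$ is $K_\tau^W$ divided by its sum over all classes, and Mehler's formula for that sum gives (3).

*Proof of Theorem 1.* Let $E_n$ be the bottom of the spectrum on $U_n$ for $W=\frac12|z|^2$. Since $e^\tau\sim2L$, Lemma 1 and (3) give the power law with

$$\gamma_n=E_n-n.\tag{4}$$

Deleting a string from a trivial braid leaves a trivial braid, so $\gamma_n$ is nondecreasing.

Prescribing the winding angles replaces $U_n$ by the maximal abelian cover, on which the functions $\alpha_{ij}=\arg(z_i-z_j)$ are single-valued. Take $\psi\in C_c^\infty(M_n)$ and $0\ne h\in C_c^\infty(\mathbb R)$, and consider

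$$\psi\prod_{i<j}h(\alpha_{ij}/R).\tag{5}$$

The gradients of the $\alpha_{ij}$ are bounded over $\operatorname{supp}\psi$. Summing over the sheets therefore shows that the Rayleigh quotient of (5) tends to that of $\psi$ as $R\to\infty$. The diagonals have zero capacity, so the infimum over $\psi$ is the oscillator ground energy $n$. The exponent is thus at most zero, and it cannot be negative. For $n=2$ the abelian cover is universal, so $\gamma_2=0$.

It remains to prove $\gamma_3>0$. Put

$$w_1=\frac{z_2-z_1}{\sqrt2},\quad w_2=\frac{2z_3-z_1-z_2}{\sqrt6},\quad r^2=|w_1|^2+|w_2|^2,\quad\zeta=\frac{w_2}{w_1}.$$

The shape $\zeta$ takes values in $\mathbb C\setminus\{\pm1/\sqrt3\}$. Let $\lambda$ be the hyperbolic density of this domain, with curvature $-1$. On $U_3$, $\zeta$ lifts to a holomorphic map $\tilde\zeta$ into the upper half-plane. The function $h=(\operatorname{Im}\tilde\zeta)^{1/2}$ is invariant under dilations and satisfies

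$$\Delta h=-\frac{\lambda(\zeta)^2(1+|\zeta|^2)^2}{4r^2}\,h\le-\frac b{r^2}\,h .$$

Here $b>0$, because $\lambda(\zeta)(1+|\zeta|^2)$ is positive, continuous, and tends to infinity at the two punctures and at $\infty$.

Let $\gamma>0$ solve $\gamma(\gamma+2)=b$. Since $r$ is the radius in $\mathbb R^4$, we have $\Delta(r^\gamma h)\le0$. Therefore $f=r^\gamma h\,e^{-|z|^2/2}$ satisfies $Hf\ge(3+\gamma)f$. A positive supersolution bounds the spectrum from below, so $\gamma_3\ge\gamma>0$. ∎

**Lemma 2.** *(i) If a test function $\psi$ on $U_n$ is supported where the $m$ strings of a set $A$ lie in an open square of side $\ell$, then*
$$\tfrac12\sum_{i\in A}\int|\nabla_i\psi|^2\ge a_m\ell^{-2}\|\psi\|^2.$$

*(ii) Let $Q_j$ be disjoint open squares, let $\sum m_j=n$, and let $U_{m_j}(Q_j)$ be the part of $U_{m_j}$ over $Q_j^{m_j}$. Then $\prod_jU_{m_j}(Q_j)$ embeds in $U_n$ by a local isometry that preserves the positions of the strings.*

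*Proof.* (i) Deleting the other strings, while recording their positions, gives a local isometry $U_n\to U_m\times\mathbb C^{n-m}$. It is a covering of its image. Let $\bar\psi^2$ be the sum of $\psi^2$ over its fibres. Then $\|\bar\psi\|=\|\psi\|$, and by Cauchy–Schwarz the energy in the variables $A$ does not increase. Apply the definition of $a_m$ to $\bar\psi$ with the other positions fixed.

(ii) The configuration space of a square includes into that of the plane by a homotopy equivalence. So each factor is connected and simply connected, and the map of the product to $M_n$ lifts to $U_n$. The deletion maps recover every factor, so the lift is injective. ∎

**Lemma 3.** *$\lim a_m/m^2=\inf_{m\geq1} a_m/m^2=g$, and $4\cdot10^{-4}<g\le\pi^2/2$.*

*Proof.* By Lemma 2(i), $a_m$ is nondecreasing. Products of test functions in $k^2$ subsquares give $a_{k^2m}\le k^4a_m$ by Lemma 2(ii). Taking $k=\lceil\sqrt{n/m}\,\rceil$ yields $\limsup a_n/n^2\le a_m/m^2$, which proves the first statement. The functions (5) give $a_2\le2\pi^2$, so $g\le\pi^2/2$.

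Now let $n\ge3$ and fix all points except $z_i$. The fundamental group of the resulting punctured plane injects into that of $M_n$ [14]. Hence each component of its preimage in $U_n$ is conformally the hyperbolic plane, whose spectrum starts at $1/4$. It follows that

$$q(\psi)\ge\frac18\int\sum_i\lambda_i^2\,\psi^2,$$

where $\lambda_i$ is the hyperbolic density at $z_i$ of $\mathbb C\setminus\{z_j:j\ne i\}$.

By [15], the density of $\mathbb C\setminus\{0,1\}$ is at least $1/\big(|z|(|\log|z||+c_0)\big)$, where $c_0=\Gamma(1/4)^4/4\pi^2<4.38$. It is therefore at least $1/c_0$ for $|z|\le1$.

Consider $m\ge3$ of the points lying in a set of diameter $d$, and choose a farthest pair among them. Compare with the plane punctured only at that pair. Each of the other $m-2$ points then has $\lambda_i\ge1/(c_0d)$. Cutting the unit square into $N^2$ equal squares gives

$$a_n\ge\frac{N^2(n-2N^2)}{16c_0^2}.$$

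With $n=4N^2$ we obtain $g\ge1/(128c_0^2)>4\cdot10^{-4}$. ∎

For $z\in\mathbb C^n$ put $\mu_z=n^{-1}\sum_i\delta_{z_i/\sqrt n}$. From now on $G$ denotes a centred isotropic Gaussian density on $\mathbb C$.

**Lemma 4.** *For each $G$ there are $\varepsilon_n\to0$ such that every test function on $U_n$ satisfies*
$$q(\psi)\ge n\int\big(g\|\mu_z*G\|^2-\varepsilon_n\big)\psi^2 .$$

*Proof.* Take a grid of squares of side $\ell=n^{1/4}$. Choose smooth $\chi_j$ supported in the concentric open squares of side $\ell'=\ell+\sqrt\ell$, with $\sum\chi_j^2=1$ and $\sum|\nabla\chi_j|^2\le C/\ell$. For $J=(j_1,\dots,j_n)$ put $\psi_J=\psi\prod_i\chi_{j_i}(z_i)$. The IMS formula gives

$$\sum_Jq(\psi_J)\le q(\psi)+Cn\ell^{-1}\|\psi\|^2.$$

Let $m_j(J)$ be the number of indices $i$ with $j_i=j$. Lemma 2(i) applies separately to each group of strings, even though the enlarged squares overlap. Together with $a_m\ge gm^2$, it gives

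$$q(\psi_J)\ge g\,\ell'^{-2}\sum_jm_j(J)^2\,\|\psi_J\|^2.$$

For fixed $z$, the weights $\prod_i\chi_{j_i}^2(z_i)$ form a probability law on $J$. Under this law $m_j$ has mean $n_j=\sum_i\chi_j^2(z_i)$. By Jensen's inequality,

$$q(\psi)\ge\int\Big(g\,\ell'^{-2}\sum_jn_j^2-Cn/\ell\Big)\psi^2.$$

Let $f$ spread the mass $n_j/n$ uniformly over the $j$-th grid square scaled by $n^{-1/2}$. Then $\ell^{-2}\sum n_j^2=n\|f\|^2\ge n\|f*G\|^2$. The density $f$ is obtained from $\mu_z$ by moving mass a distance $O(\ell/\sqrt n)$, so

$$\|f*G-\mu_z*G\|\le C\ell n^{-1/2}\|\nabla G\|.$$

Since $\|\mu_z*G\|\le\|G\|$ and $\ell'/\ell\to1$, the lemma follows. ∎

**4.** We pass to the medium. Three facts about anchors will be used.

First, $\mu_x\to\rho$ weakly. Indeed, every limit is a probability measure bounded by each admissible $\sigma$, hence by $\rho$.

Second, if $X$ is a smooth diffeomorphism of the plane, the anchors $\sqrt n\,X(x_i/\sqrt n)$ have profile $X_*\rho$. For fixed $\ell$ and large $n$, the preimage of a square of side $\ell$ is nearly a parallelogram. It is covered by squares of side $\ell_0\ll\ell$ with relative excess area $O(\ell_0/\ell)$.

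Third, every profile occurs. Cut the plane into squares of side $n^{1/4}$. In each square place the centres of a $k\times k$ subdivision, where $k=\lceil n^{1/4}\sqrt M\,\rceil$ and $M$ is the supremum of $\rho(\cdot/\sqrt n)$ on that square. Then delete the surplus points.

Call a path in $U_n$ *tame* if all strings stay in $|z_i|\le C\sqrt n$, have speed at most $C$, and keep mutual distances at least $1/C$. Call a test function $\Psi\ge0$ *attached* to $\tilde x$ if $\|\Psi\|=1$, $\Psi\le e^{Cn}$, and every point of its support is joined to $\tilde x$ by a tame path of duration 1. The constants $C$ never depend on $n$.

**Lemma 5.** *If $x$ has profile $\rho$ and $\delta>0$, then for large $n$ there is $\Psi$ attached to $\tilde x$ with $q(\Psi)\le n(g\|\rho\|^2+\delta)$.*

*Proof.* Take a grid of half-open squares of large fixed side $\ell$, with centres $c_j$ and occupation numbers $m_j$. The $m_j$ are bounded because the anchors are separated. For each of their finitely many nonzero values $m$, fix a normalized $\psi_m\ge0$ on the cover over one open square, with $q(\psi_m)\le(a_m+1)/\ell^2$. Let $\Psi$ be the product of their translates, as in Lemma 2(ii). Then $\Psi\le e^{Cn}$.

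For any $\delta'>0$, Lemma 3 gives $a_m+1\le(g+\delta')m^2+C_{\delta'}m$ for $m\ge1$. Also

$$\ell^{-2}\sum_jm_j^2\le\sum_jm_j\,\sigma(c_j/\sqrt n)=n\Big(\int\sigma\rho+o(1)\Big).$$

Choosing $\delta'$, then $\sigma$, then $\ell$ gives the bound on $q(\Psi)$.

To construct the paths, first shrink each square, with its anchors, to half its size about its centre. Along the way, mutual distances decrease by at most a factor 2. Each cluster now lies in a fixed compact set of configurations in its open square. Lift it into a fixed compact subset of $U_m(Q_j)$. Choose the embedding in Lemma 2(ii) so that these lifts correspond to the end of the shrinking path from $\tilde x$.

Since $U_m(Q_j)$ is connected, each cluster can be moved to any point of $\operatorname{supp}\psi_m$ along a path of bounded length inside a fixed compact set. Performing these motions simultaneously gives a tame path. ∎

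*Proof of Theorem 2.* Take $W=\frac12|z|^2$. Pointwise,

$$g\rho^2+\big(W-\tfrac32\kappa\big)\rho\ge-\frac1{4g}\big(\tfrac32\kappa-W\big)_+^2\qquad(\rho\geq0),$$

with equality for $\rho=\rho_*$. Direct integration gives

$$\int\rho_*=1,\qquad\int|z|^2\rho_*=\kappa,\qquad\min F=F(\rho_*)=\kappa.\tag{6}$$

By scaling, the bottom of the spectrum for the potential $W_n$ is $E_n/\sqrt n$. We have

$$g\|\mu_z*G\|^2+\int W\,d\mu_z=F(\mu_z*G)-\tfrac12\int|z|^2G.$$

So Lemma 4 with narrow $G$ gives $\liminf E_n/n^{3/2}\ge\kappa$. Lemma 5 with profile $\rho_*$ gives $\limsup E_n/n^{3/2}\le\kappa$, since on $\operatorname{supp}\Psi$ each string is within a bounded distance of its anchor. Now use (4) and Lemma 3. ∎

**Lemma 6.** *Let $W\ge0$ be locally Lipschitz, and let $x$ have profile $\rho$. Fix $S\ge0$ and $v$. If $t_n\to\infty$ and $L=2(S\sqrt n+t_n)$, then*
$$-\log K_L^{W_n}(x,x;1)\le2n^{3/2}I_S(v)+2nt_nF(\rho_S)+o(nL).$$

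*Proof.* Suppose that $w,w'$ are joined by a tame path of duration $t\in\{1,2\}$. Then

$$K_t(w,w')\ge e^{-Cn}.\tag{7}$$

To see this, keep each string within a third of the separation constant from its reference path. This fixes the homotopy class and keeps $W_n$ bounded. By the Cameron–Martin formula and Jensen's inequality, each string contributes a factor bounded below.

Put $u_t=K_t(\tilde x,\cdot)$ and $R(\Psi,t)=\int\Psi^2\log u_t$. We need four estimates.

*Start.* If $\Psi$ is attached to $\tilde x$, then $R(\Psi,1)\ge-Cn$ by (7).

*Change of test function.* Let $\Psi$ and $\Psi'$ be attached to the same point. On $\operatorname{supp}\Psi'$, (7) and $\Psi\le e^{Cn}$ give $u_{t+2}\ge e^{-Cn}\int\Psi^2u_t$. By Jensen's inequality,
$$R(\Psi',t+2)\ge R(\Psi,t)-Cn.$$

*End.* For attached $\Psi$,
$$K_{2t}(\tilde x,\tilde x)=\|u_t\|^2\ge\Big(\int\Psi u_t\Big)^2\ge e^{2R(\Psi,t)-Cn}.$$

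*Motion.* Let $\Psi_t^2$ be transported by a smooth vector field $V$, and put $p=\nabla\log u_t$. Equation (1) and integration by parts give

$$\frac d{dt}R(\Psi_t,t)=\int\Big[\tfrac12\Psi_t^2|p|^2+\Psi_t\,p\cdot(\Psi_tV-\nabla\Psi_t)-\Psi_t^2\sum_iW_n(z_i)\Big].$$

Completing the square in $p$ and integrating by parts again,

$$\frac d{dt}R(\Psi_t,t)\ge-q(\Psi_t)-\int\Big[\tfrac12|V|^2+\tfrac12\operatorname{div}V+\sum_iW_n(z_i)\Big]\Psi_t^2.\tag{8}$$

Divide $[0,S]$ into $N$ intervals of length $\eta$. Move every string with velocity $v_s(z_i/\sqrt n)$, letting $s$ advance at rate $n^{-1/2}$. Then $\operatorname{div}V=O(\sqrt n)$.

At the start of the $k$-th interval, $k=0,\dots,N-1$, the transported anchors have profile $\rho_{k\eta}$. Attach to them a function from Lemma 5, and transport it through the interval. The flow is uniformly bi-Lipschitz, so this function remains attached to the transported anchors.

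Within one interval the derivative of the flow is $1+O(\eta)$. The logarithm of its Jacobian on $\mathbb C^n$ has gradient of norm $O(1)$, since each of its $n$ planar components is $O(n^{-1/2})$. Hence

$$q(\Psi_t)\le(1+O(\eta))\,n\big(g\|\rho_{k\eta}\|^2+\delta\big)+o(n),$$

where $O(\eta)$ depends only on $v$. The last integral in (8) equals $n\int(\frac12|v_s|^2+W)\rho_s+o(n)$.

After the last interval, attach a function for the profile $\rho_S$, and use (8) with $V=0$ for a time $t_n-2N-1$. The total time is then $L/2$. The start, the $N$ changes and the end cost $O(n)=o(nL)$ in all. Let $n\to\infty$, and then $\eta,\delta\to0$. ∎

The next lemma converts a motion of particles into a smooth deformation.

**Lemma 7.** *Fix a profile $\rho$ and $\delta>0$. For every sufficiently narrow $G$ there are $\varepsilon>0$ and a smooth $r\ge0$, supported within distance 1 of $\operatorname{supp}\rho$, with $\|r\|_1+\|r\|\le\delta$ and the following property. Let $\xi:[0,S]\to\mathbb C^m$ be smooth, and put $\varrho_s=m^{-1}\sum_iG(\cdot-\xi_i(s))$. If $\|\varrho_0-\rho*G\|_\infty\le\varepsilon$, then some $v$ satisfies*
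$$\rho_s\le\varrho_s+r,\qquad\int|v_s|^2\rho_s\le\frac{|\xi'(s)|^2}m .$$

*Proof.* The function $1_{\operatorname{supp}\rho}\big((\rho-\rho*G)_++\varepsilon\big)$ is bounded and upper semicontinuous. Its $L^1$ and $L^2$ norms are small when $G$ is narrow and $\varepsilon$ is small. Let $r$ be a smooth majorant with nearly the same norms. Then $\rho\le\varrho_0+r$.

Put $j_s=m^{-1}\sum_i\xi_i'(s)G(\cdot-\xi_i(s))$ and $v=j/(\varrho+r)$. This field is smooth and bounded, and $\varrho_s+r$ solves its continuity equation. The ratio $\rho_s/(\varrho_s+r)$ is constant along trajectories, so it is at most 1. By Cauchy–Schwarz,

$$\int|v_s|^2\rho_s\le\int\frac{|j_s|^2}{\varrho_s}\le\frac{|\xi'(s)|^2}m.$$

Finally, cut off $v$ outside the compact set swept out by $\operatorname{supp}\rho$. ∎

*Proof of Theorem 3(a), (b).* Adding a constant to $W$ changes both sides equally, so assume $W\ge1$. The factor $p_L(x,x)$ contributes $O(n\log L)=o(nL)$ to $\Lambda$.

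Lemma 6 gives the upper bounds on $\Lambda$. For (a) take $S=0$. For (b) take $S<T/2$, let $S\uparrow T/2$, and minimize over $v$.

For the lower bounds, fix $G$ and define on $\mathbb C^n$

$$\mathcal U(z)=n\Big(g\|\mu_z*G\|^2+\int W\,d\mu_z-\varepsilon_n\Big).$$

This function is bounded, Lipschitz, and nonnegative for large $n$. By Lemma 4, $H\ge\mathcal U$ as quadratic forms. For $t\ge1$ put

$$\varphi(t,z)=\inf_{\Gamma(t)=z}\Big\{\tfrac14|\Gamma(1)-x|^2+\int_1^t\Big(\tfrac12|\Gamma'|^2+\mathcal U(\Gamma)\Big)\Big\},\qquad D=\inf_z\varphi(L/2,z),\tag{9}$$

where $\Gamma$ runs over smooth paths in $\mathbb C^n$.

The value function $\varphi$ is locally Lipschitz and grows quadratically in $z$. Dynamic programming gives $\partial_t\varphi+\frac12|\nabla\varphi|^2\le\mathcal U$ almost everywhere. Since $\mathcal U\ge0$, the bounded Lipschitz function $\bar\varphi=\min(\varphi,D)$ satisfies the same inequality on $[1,L/2]\times\mathbb C^n$.

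Put $f=e^{\bar\varphi}u_t$, with $u_t=K_t(\tilde x,\cdot)$. Then

$$\frac12\frac d{dt}\|f\|^2=\int\Big(\partial_t\bar\varphi+\tfrac12|\nabla\bar\varphi|^2-\sum_iW_n(z_i)\Big)f^2-q(f)\le0.$$

At $t=1$ we have $e^{2\bar\varphi}u_1\le e^{|z-x|^2/2}p_1(x,z)\le1$, so $\|f\|^2\le\int u_1\le1$. At $t=L/2$ we have $\bar\varphi=D$. Consequently

$$K_L^{W_n}(x,x;1)=\|u_{L/2}\|^2\le e^{-2D}.\tag{10}$$

The constant path shows that $D\le C_1nL$ for large $n$, with $C_1$ independent of $G$. It suffices to consider paths whose value in (9) is at most $2C_1nL$.

In case (a), such paths satisfy $|\Gamma(t)-x|^2\le CnL^2=o(n^2)$. Hence $\mu_{\Gamma(t)}\to\rho$ in the 1-Wasserstein distance, uniformly in $t$ and $\Gamma$. It follows that

$$2D\ge nL\Big(g\|\rho*G\|^2+\int W\rho-o(1)\Big).$$

Letting $G$ shrink proves (a).

In case (b), put $\xi(s)=n^{-1/2}\Gamma\big(1+s(L-2)/T\big)$ for $0\le s\le T/2$. Define $\varrho_s$ as in Lemma 7, and let $\nu_s$ be the empirical measure of $\xi(s)$. The value of $\Gamma$ is at least

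$$(1-o(1))\,n^{3/2}\int_0^{T/2}\Big(\frac{|\xi'|^2}{2n}+g\|\varrho_s\|^2+\int W\,d\nu_s-\varepsilon_n\Big)ds.\tag{11}$$

Since $|\Gamma(1)-x|^2=O(n^{3/2})=o(n^2)$, we have $\varrho_0\to\rho*G$ uniformly. So Lemma 7 applies for large $n$ and gives a field $v$ with

$$\int|v_s|^2\rho_s\le\frac{|\xi'|^2}n,\qquad\|\rho_s\|\le\|\varrho_s\|+\delta,\qquad\int W\rho_s\le\int W\,d\nu_s+C\Big(\delta+\int|z|G\Big).$$

Use $(a+\delta)^2\le(1+\delta)a^2+\delta+\delta^2$ and the bound on the value of $\Gamma$. The integral in (11) is then at least

$$I_{T/2}(v)-C\Big(\delta+\int|z|G\Big)-o(1),$$

with $C$ independent of $\delta$ and $G$. Since $I_{T/2}(v)\ge A_T/2$, (10) proves (b) when $G$ shrinks and $\delta\to0$. ∎

*Proof of Theorem 3(c), (d).* Apply (3) with $\omega=n^{-1/2}$ and $\tau=\sqrt n\,\theta$, where $\sinh\theta=L/\sqrt n$. In this proof $F$ and $K$ refer to the auxiliary potential $W=\frac12|z|^2$. We have $\tau\to\infty$ and $\log L=o(\tau)$. Therefore

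$$\Lambda=-\log K_\tau^{W_n}(x,x;1)-n^{3/2}\tanh\frac\theta2\int|z|^2\rho+o(n\tau).\tag{12}$$

Lemma 1 and Theorem 2 give $-\log K_\tau^{W_n}\ge n\tau(\kappa-o(1))$. For $\rho=\rho_*$, Lemma 6 with $S=0$ gives the reverse bound. Now (6), (12) and $\theta-\tanh(\theta/2)\ge\theta/2$ prove (d).

For a general profile, fix $\delta$ and a narrow $G$, and then one large $m$. Apply Lemma 7 to the straight path from $m$ anchors of profile $\rho$ to $m$ anchors of profile $\rho_*$, both scaled by $m^{-1/2}$. This gives a field $v$ on $[0,1]$ with $\rho_1\le\varrho_1+r$. Hence $F(\rho_1)$ exceeds $\kappa$ by an arbitrarily small amount.

In case (c) we have $\theta\to\infty$. Lemma 6 with $S=1$ and $t_n=\tau/2-\sqrt n$ then gives $-\log K_\tau^{W_n}\le n\tau(\kappa+o(1))$. The second term in (12) is $O(n^{3/2})=o(n\tau)$, and $\theta\sim\log(L/\sqrt n)$. This proves (c). ∎

We finish with the law of deformation. Take $n=N^2$ strings anchored on an $N\times N$ square lattice of unit spacing, with $1\ll L\ll\sqrt n$ and $W=0$. Deform both end planes by the same smooth macroscopic diffeomorphism $X$. Theorem 3(a) gives

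$$\frac{\Lambda}{nL}\longrightarrow g\int_{[0,1]^2}\frac{dz}{|\det DX(z)|}.$$

In units of temperature, the constraint of being unentangled thus produces a pressure $g\rho^2$ and a bulk modulus $2g\rho^2$. Area-preserving deformations cost nothing at this order.

Longer strings relieve this pressure by swelling, at the cost given by $A_T$. For the profile $\rho_*$, dilation by a factor $a(s)$ has total action $\frac\kappa2\int_0^T(a'^2+a^{-2})\,ds$. The ellipsoidal shape

$$a(s)^2=\cosh^2\frac\theta2-\frac{(s-T/2)^2}{\cosh^2(\theta/2)},\qquad\sinh\theta=T,$$

gives $\kappa(\theta-\tanh\frac\theta2)$. By Theorem 3(b) and (d), this shape is optimal.

The exact value of $g$ is not determined here. The wandering of an individual string, studied in [5, 6], also remains open.
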